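# The curvature-dimension condition does not depend on the transport cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kell proved that a lower Ricci bound on a Finsler manifold gives the curvature-dimension inequalities along $p$-Wasserstein and Orlicz–Wasserstein geodesics. For metric measure spaces, independence of $p$ has been known in finite dimension under non-branching hypotheses. We prove it with no non-branching hypothesis, for all $p\in[1,\infty)$ and $N\in(1,\infty]$, and for reference measures of possibly infinite mass. The inequalities then hold for every convex nondecreasing function of the distance.

## 1. Results

Throughout, $(X,d)$ is a complete separable metric space, $m$ is a Borel measure that is finite on bounded sets, $K\in\mathbb R$, and $N\in(1,\infty]$. We write $|\mu|$ for the mass of a measure, $\|\cdot\|$ for the total variation norm, and $\operatorname{Ent}(\rho m)=\int\rho\log\rho\,dm$. A measure is *admissible* if it has bounded support and a bounded density with respect to $m$.

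A *plan* is a finite Borel measure $\eta$ on the space of constant-speed minimizing geodesics $\gamma:[0,1]\to X$. Put $\ell(\gamma)=d(\gamma_0,\gamma_1)$, and let $\eta_t$ be the image of $\eta$ under $\gamma\mapsto\gamma_t$. A coupling is *$L$-optimal* if it minimizes $\int L(d(x,y))$ for its marginals. A plan is $L$-optimal if its endpoint coupling is.

For $t\in(0,1)$ let $\beta^\infty_t(\ell)=e^{K(1-t^2)\ell^2/6}$. For finite $N'>1$, put $\xi=\ell\sqrt{|K|/(N'-1)}$ and
$$\beta_t^{N'}(\ell)=\Big(\frac{\sin t\xi}{t\sin\xi}\Big)^{N'-1}\quad(K>0),\qquad \beta_t^{N'}(\ell)=\Big(\frac{\sinh t\xi}{t\sinh\xi}\Big)^{N'-1}\quad(K<0).$$
The value is $1$ if $\xi=0$, and $+\infty$ if $K>0$ and $\xi\ge\pi$.

Let $U$ be continuous and convex on $[0,\infty)$ with $U(0)=0$. The function $v(r)=U(r)/r$ is nondecreasing, and we set $v(0)=v(0+)\in[-\infty,\infty)$. For a plan with $\eta_t=\rho_tm$ for all $t$, consider
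$$\int U(\rho_t)\,dm\le\int\Big[(1-t)\,v\Big(\frac{\rho_0(\gamma_0)}{\beta^{N'}_{1-t}(\ell)}\Big)+t\,v\Big(\frac{\rho_1(\gamma_1)}{\beta^{N'}_{t}(\ell)}\Big)\Big]d\eta.\tag{1}$$
There are two standard families of pairs $(U,N')$.

* **Sturm's family** [10]. If $N<\infty$, take $U(r)=-r^{1-1/N'}$ for all $N'\in[N,\infty)$. If $N=\infty$, take $U(r)=r\log r$ and $N'=\infty$.
* **Lott and Villani's family** [8]. Take $N'=N$ and all $U\in\mathcal{DC}_N$. This means that $x\mapsto x^NU(x^{-N})$ is convex, or that $x\mapsto e^xU(e^{-x})$ is convex if $N=\infty$.

Fix either family; the theorem holds for each. Call a plan *good* if $\eta_t\ll m$ for all $t$ and (1) holds for all $t\in(0,1)$ and all pairs in the family.

**Definition.** The space satisfies $\mathrm{CD}_L(K,N)$ if any two admissible probability measures are joined by a good $L$-optimal plan. For $L(r)=r^p$ we write $\mathrm{CD}_p(K,N)$.

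The case $p=2$ is the usual condition $\mathrm{CD}(K,N)$, tested on admissible measures. Section 6 treats unbounded test measures.

### Previous results

* Kell [6] introduced $\mathrm{CD}_p$ and its Orlicz analogue. He proved them on smooth Finsler manifolds with $\mathrm{Ric}_N\ge K$, for $1<p<\infty$ and for smooth strictly convex $L$.
* Akdemir, Cavalletti, Colinet, McCann and Santarcangelo [1, Theorem 1.1] proved $\mathrm{CD}_p(K,N)\Rightarrow\mathrm{CD}_q(K,N)$ for $p,q>1$. They assume that $N<\infty$, that $m(X)=1$, and that the space is both $p$- and $q$-essentially non-branching. To my knowledge, this is the strongest previous result on independence of the exponent.
* Cavalletti, Gigli and Santarcangelo [3], combined with Cavalletti and Milman [4], cover $p=1$. They too assume $N<\infty$, finite mass and essential non-branching. Li [7] extended the globalization theorem of [4] to locally finite measures.

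Finite-dimensional RCD spaces are non-branching [5], but CD spaces can branch heavily [9]. The results above do not cover such spaces, nor nonsmooth spaces with $N=\infty$, even $\mathrm{RCD}(K,\infty)$ spaces.

### New results

**Theorem 1.** Let $L_0:[0,\infty)\to\mathbb R$ be convex, strictly increasing, and $C^2$ on $(0,\infty)$. If $(X,d,m)$ satisfies $\mathrm{CD}_{L_0}(K,N)$, then it satisfies $\mathrm{CD}_L(K,N)$ for every convex nondecreasing $L:[0,\infty)\to\mathbb R$.

No non-branching, local compactness or finiteness of $m(X)$ is assumed, and $K$ and $N$ are unchanged.

**Corollary 2.** For $K\in\mathbb R$ and $N\in(1,\infty]$, the conditions $\mathrm{CD}_p(K,N)$, $1\le p<\infty$, are all equivalent. If they hold, then any two admissible probability measures are also joined by

1. a good plan inducing a $W_\infty$-geodesic;
2. for each convex strictly increasing $L$ with $L(0)=0$, a good plan inducing a geodesic of the Orlicz–Wasserstein distance $w_L$.

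For example, on any $\mathrm{CD}(K,\infty)$ space and for each $p\in[1,\infty]$, admissible probability measures are joined by a $W_p$-geodesic with
$$\operatorname{Ent}(\eta_t)\le(1-t)\operatorname{Ent}(\eta_0)+t\operatorname{Ent}(\eta_1)-\frac K2\,t(1-t)\int\ell^2\,d\eta .$$

### Method

We cut an $L$-optimal transport into thin pieces and replace each piece by a good $L_0$-optimal plan. In a branching space the replacements may use entirely different geodesics. The main point is to choose the pieces so that the replacements have asymptotically no excess overlap at intermediate times, whichever geodesics they use.

Slicing along level sets of an intermediate Kantorovich potential is an idea of Cavalletti [2] and Cavalletti–Milman [4]. Our width inequality (14) plays the role of their third-order estimate. We use no needle decomposition. The regularity that they obtain from non-branching and finite dimension is replaced by an information-theoretic argument in Section 3.

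## 2. Preliminaries

Goodness is unchanged when a plan is multiplied by $c>0$. Indeed, $U(cr)/c$ belongs to the same family as $U$, up to a positive factor or a linear term. So the hypothesis applies to any two admissible measures of equal mass.

Let $K^-=\max(-K,0)$. The product formula for $\sinh$ gives $\beta_t^{N'}(\ell)\ge e^{-K^-(1-t^2)\ell^2/6}$. Hence every good plan with admissible endpoints satisfies
$$\operatorname{Ent}(\eta_t)\le(1-t)\operatorname{Ent}(\eta_0)+t\operatorname{Ent}(\eta_1)+\frac{K^-}2t(1-t)\int\ell^2d\eta.\tag{2}$$
For Sturm's family with $N<\infty$, use $N'(1-x^{-1/N'})\uparrow\log x$. In the other cases take $U(r)=r\log r$.

We use the following compactness fact. Suppose that plans of bounded mass are carried by geodesics in a fixed ball, and that their densities at each rational time in $(0,1)$ are uniformly integrable. Then these time marginals are tight. The curves are equi-Lipschitz, so the plans are tight by Arzelà–Ascoli. In particular, an entropy bound at each rational time suffices.

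**Lemma 3 (closure).** Let $\mu_i=\rho_im$, $i=0,1$, be admissible probability measures. For each $n$ let $\eta^n=\sum_k\alpha_{n,k}\eta^{n,k}$ be a finite sum, where $\alpha_{n,k}>0$ and the $\eta^{n,k}$ are good plans with $\eta^{n,k}_i\le\mu_i$. Define the *overlap*
$$\Omega_{n,t}=\sum_k\alpha_{n,k}\mathbf 1_{\{\rho_t^{n,k}>0\}}.$$
Suppose that $\|\eta_i^n-\mu_i\|\to0$ for $i=0,1$, and that $\int(\Omega_{n,t}-1)^+dm\to0$ for each rational $t\in(0,1)$. Then a subsequence of $\eta^n$ converges weakly to a good plan from $\mu_0$ to $\mu_1$.

*Proof.* All the geodesics lie in a fixed closed ball $B$. Fix a rational $t$ and put $q_n=\max(\Omega_{n,t},1)$, so that $q_n\to1$ in $L^1(B,m)$. Let $\mathcal R_t(\cdot)$ be the right side of (1), formed with the fixed densities $\rho_0,\rho_1$. Jensen's inequality, $U(0)=0$ and the monotonicity of $v$ give
$$\int_Bq_nU(\rho_t^n/q_n)\,dm\le\sum_k\alpha_{n,k}\int U(\rho_t^{n,k})\,dm\le\mathcal R_t(\eta^n).\tag{3}$$
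In the same way, (2) gives $\int\rho_t^n\log(\rho_t^n/q_n)\,dm\le C$, with $C$ independent of $n$ and $t$. For $A>1$ we have $\rho\le Aq+\rho\log_+(\rho/q)/\log A$. Hence $(\rho_t^n)_n$ is uniformly integrable.

Pass to a subsequence with $\eta^n\to\eta$ weakly. For rational $t$ we then have $\eta_t=\rho_tm$, and both $\rho_t^n$ and $\rho_t^n/q_n$ converge to $\rho_t$ weakly in $L^1(B,m)$.

The lower limit of the left side of (3) is at least $\int U(\rho_t)\,dm$. To see this, write $U$ as an affine function plus a nonnegative convex function. The affine part converges. For the other part, use $q_n\ge1$ and weak lower semicontinuity.

Also $\limsup\mathcal R_t(\eta^n)\le\mathcal R_t(\eta)$. Indeed, after replacing $v$ by $\max(v,-A)$, the integrand is a bounded continuous function of $(\ell,\rho_0(\gamma_0),\rho_1(\gamma_1))$. By Lusin's theorem, $\rho_i$ agrees with a continuous function with the same bounds outside a set of small $\mu_i$-measure. That set also has small $\eta_i^n$-measure for large $n$. So the truncated integrals converge, and we let $A\to\infty$.

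Thus (1) and $\operatorname{Ent}(\eta_t)\le C$ hold for rational $t$. The entropy bound extends to all $t$ and makes $t\mapsto\rho_t$ weakly continuous in $L^1$. The left side of (1) is therefore lower semicontinuous in $t$. The right side is upper semicontinuous by Fatou's lemma. So (1) holds for all $t\in(0,1)$. ∎

### Regular costs

Call $L$ *regular* if it is a smooth bijection $\mathbb R\to\mathbb R$ with $L(0)=0$, $L'>0$ and $L''>0$. Then $\Theta=L^{-1}$ is smooth, increasing and concave.

Up to an additive constant, every convex nondecreasing $L$ on $[0,\infty)$ is a locally uniform limit of regular costs $L_n$. To construct them, extend $L$ by a constant to the left, mollify, add $(r+e^r)/n$, and subtract the value at $0$. By Lemma 3 with one summand, good $L_n$-optimal plans with fixed endpoints subconverge to a good plan, which is $L$-optimal.

**It therefore suffices to prove Theorem 1 for regular $L$.** We assume $\mathrm{CD}_{L_0}(K,N)$ through the end of Section 5.

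Take a regular $L$ and two admissible measures of equal mass, with supports $X_0,X_1$. Kantorovich duality [11, Theorem 5.10] gives bounded Lipschitz functions $\varphi$ on $X_0$ and $\psi$ on $X_1$ such that the *defect*
$$e(x,y)=L(d(x,y))-\varphi(x)+\psi(y)$$
is nonnegative, and a coupling is optimal exactly when it is concentrated on $\Gamma=\{e=0\}$. For $z\in X$ and $0<r<1$, convexity gives the inequality that also underlies [6]:
$$\varphi(x)-\psi(y)\le L(d(x,y))\le rL\Big(\frac{d(x,z)}r\Big)+(1-r)L\Big(\frac{d(z,y)}{1-r}\Big).\tag{4}$$
The second inequality is an equality exactly when $z$ belongs to
$$Z_r(x,y)=\{z:\ d(x,z)=r\,d(x,y),\ d(z,y)=(1-r)\,d(x,y)\}.$$

**Lemma 4 (crossing).** Let $(x,y),(x',y')\in X_0\times X_1$ have distances $\ell,\ell'$ and defects $e,e'$. If $Z_r(x,y)\cap Z_r(x',y')\neq\emptyset$ with $0<r<1$, then
$$r(1-r)(\ell-\ell')^2\le C(e+e'),$$
$$|\varphi(x)-\varphi(x')|\le Cr|\ell-\ell'|+e+e',\qquad|\psi(y)-\psi(y')|\le C|\ell-\ell'|+e+e'.$$
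Here $C$ depends only on $L$ and $\operatorname{diam}(X_0\cup X_1)$.

*Proof.* Since $d(x,y')\le r\ell+(1-r)\ell'$, there is $c>0$ with
$$\varphi(x)-\psi(y')\le rL(\ell)+(1-r)L(\ell')-c\,r(1-r)(\ell-\ell')^2.$$
Adding the symmetric inequality gives the first claim. Subtracting $\varphi(x')-\psi(y')=L(\ell')-e'$, or $\varphi(x)-\psi(y)=L(\ell)-e$, and using symmetry gives the other two. ∎

## 3. Optimal plans that are continuous at the endpoints

**Proposition 5.** Let $L$ be regular and $\lambda,\theta>0$. Let $\pi$ be an $L$-optimal coupling of admissible measures $\nu_0,\nu_1$, concentrated on $\{d\ge\lambda\}$. For every sufficiently small $\kappa>0$ there is an $L$-optimal plan $\eta$ from $\nu_0$ to $\nu_1$, concentrated on $\{\ell\ge\lambda\}$, with
$$\frac1\kappa\int_\kappa^{2\kappa}\|\eta_r-\nu_0\|\,dr\le\theta .$$

*Proof.* Normalize the mass to $1$ and take potentials $\varphi,\psi$. Let $B$ be a closed ball containing all geodesics from $X_0$ to $X_1$. Let $\kappa\le1/8$, and let $\varepsilon\in(0,1)$ satisfy $L(\lambda)-2\varepsilon\ge L(\lambda/2)$. The constants $c,C>0$ do not depend on $\kappa,\varepsilon,r$, or on the shifts $\sigma_0,\sigma_1\in[0,1]$ below.

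**Step 1: replacement on boxes.** Put
$$P_0=\frac{\varphi(x)}{\kappa\varepsilon}+\sigma_0,\qquad P_1=\frac{\psi(y)}{\varepsilon}+\sigma_1,\qquad k=(k_0,k_1)=(\lfloor P_0\rfloor,\lfloor P_1\rfloor).$$
Split $\pi$ into finitely many nonzero pieces $\pi^k$ according to the value of $k$. Let $\eta^k$ be a good $L_0$-optimal plan between the marginals of $\pi^k$, and put $\eta^\varepsilon=\sum_k\eta^k$. The endpoints of $\eta^k$-almost every geodesic still have label $k$.

On each box used, $\varphi(x)-\psi(y)\ge L(\lambda)-2\varepsilon$. Hence $L(\ell)\ge L(\lambda)-2\varepsilon$ holds $\eta^\varepsilon$-almost everywhere.

The function $\Lambda=L_0\circ\Theta$ is $C^2$ with positive derivative on $(0,\infty)$. So on each box
$$L_0(d(x,y))\ge\Lambda(\varphi(x)-\psi(y))+c\,e(x,y),$$
with equality $\pi^k$-almost everywhere. The box has sides $\kappa\varepsilon$ and $\varepsilon$ in the variables $(\varphi,\psi)$. On it, $\Lambda(\varphi(x)-\psi(y))$ is therefore a function of $x$ plus a function of $y$, up to an error $C\kappa\varepsilon^2$. Comparing the $L_0$-costs of $\eta^k$ and $\pi^k$ and summing over $k$ gives
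$$\int e(\gamma_0,\gamma_1)\,d\eta^\varepsilon\le C\kappa\varepsilon^2.\tag{5}$$

**Step 2: a first entropy bound.** Fix $r\in(0,1)$. Let $\gamma,\gamma'$ have law $\eta^\varepsilon$, satisfy $\gamma_r=\gamma'_r$, and be conditionally independent given this point. Primes refer to $\gamma'$, and $H$ denotes discrete Shannon entropy. By (2) and $\sum_k\operatorname{Ent}(\eta_i^k)\le\operatorname{Ent}(\nu_i)$,
$$\operatorname{Ent}(\eta_r^\varepsilon)=\sum_k\operatorname{Ent}(\eta_r^k)+H(k\mid\gamma_r)\le\operatorname{Ent}(\nu_0)+Cr+H(k\mid\gamma_r).$$
Conditional independence gives $H(k\mid\gamma_r)=H(k\mid\gamma_r,k')\le H(k-k')$.

The geometric law maximizes entropy on $\{0,1,\dots\}$ for a given mean. Hence an integer random variable $Y$ satisfies $H(Y)\le\Psi(\mathbb E|Y|)$, where
$$\Psi(x)=(1+x)\log(1+x)-x\log x+x\log2 .$$
This function is concave and increasing, and $\Psi(0+)=0$. Thus
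$$\operatorname{Ent}(\eta_r^\varepsilon)\le\operatorname{Ent}(\nu_0)+Cr+\sum_{i=0,1}\Psi(\mathbb E|k_i-k_i'|).\tag{6}$$
Put $\Delta=|\ell-\ell'|/\varepsilon$. Lemma 4 and (5) give
$$\mathbb E\Delta^2\le\frac{C\kappa}{r(1-r)},\qquad\mathbb E|P_0-P_0'|\le C\frac r\kappa\mathbb E\Delta+C\varepsilon,\qquad\mathbb E|P_1-P_1'|\le C\,\mathbb E\Delta+C\varepsilon.\tag{7}$$
Since $|k_i-k_i'|\le1+|P_i-P_i'|$, we obtain, uniformly in $\varepsilon$ and the shifts,
$$\operatorname{Ent}(\eta_r^\varepsilon)\le C(\kappa,r)\quad(0<r<1),\qquad\operatorname{Ent}(\eta_r^\varepsilon)\le C\quad(\kappa\le r\le2\kappa).\tag{8}$$

**Step 3: a better crossing estimate.** For $z\in B$ and $\tau\in[1/2,2]$ put
$$f_z(\tau)=\inf_{y\in X_1}\big[\psi(y)+\tau L(d(z,y)/\tau)\big].$$
The functions in brackets have first and second $\tau$-derivatives bounded by a common constant $C_1$. For $r\in[0,1/4]$ and $0<h\le1/4$ define
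$$D_h(r,z)=C_1+\frac{2f_z(1-r)-f_z(1-r+h)-f_z(1-r-h)}{h^2}.$$
Semiconcavity of $f_z$ gives $D_h\ge0$. The integral of the second difference telescopes and $f_z$ is $C_1$-Lipschitz, so
$$\int_0^{1/4}D_h(r,z)\,dr\le C.\tag{9}$$

Suppose $\gamma_r=\gamma'_r=z$. By (4),
$$f_z(1-r)\ge\varphi(\gamma_0)-rL(\ell)=\psi(\gamma_1)+(1-r)L(\ell)-e.$$
Let $\Phi(\ell)=\ell L'(\ell)-L(\ell)$. Using $\gamma_1$ and $\gamma_1'$ as competitors, Taylor's formula gives
$$f_z(1-r+h)\le f_z(1-r)+e-h\Phi(\ell)+C_1h^2/2,$$
$$f_z(1-r-h)\le f_z(1-r)+e'+h\Phi(\ell')+C_1h^2/2.$$
Add these and use the symmetry in $\gamma,\gamma'$. Since $\Phi'(\ell)=\ell L''(\ell)\ge c$ on the relevant range,
$$\Delta\le C\,\frac{e+e'}{h\varepsilon}+C\,\frac h\varepsilon D_h(r,\gamma_r).\tag{10}$$

**Step 4: choice of parameters.** By (9) there is a sequence $h_n\to0$ along which the measures $\big(\int_BD_{h_n}(r,z)\,dm(z)\big)dr$ converge weakly to a finite measure $\omega$ on $[0,1/4]$. Put
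$$\delta=\big(\kappa+\omega([\kappa,2\kappa])\big)^{1/2}.$$
Then $\delta\to0$ as $\kappa\to0$. Fix a small $\kappa$, and take $h=h_n$ and $\varepsilon=\delta h_n/\kappa$ with $n$ large. Then
$$\frac1\kappa\int_\kappa^{2\kappa}\!\!\int_B\frac h\varepsilon D_h\,dm\,dr\le\delta.$$
So the set $T\subset[\kappa,2\kappa]\times B$ where $(h/\varepsilon)D_h>\sqrt\delta$ has $(dr/\kappa)\otimes m$-measure at most $\sqrt\delta$.

From now on, expectations also average over $r$ uniform in $[\kappa,2\kappa]$. By (8), the density $\rho$ of $(r,\gamma_r)$ with respect to $(dr/\kappa)\otimes m$ satisfies $\int\rho\log_+\rho\le C$. Splitting at $\rho=\delta^{-1/4}$ gives $\mathbb P((r,\gamma_r)\in T)\le C/|\log\delta|$. Use (10) and (5) off $T$, and Cauchy–Schwarz with (7) on $T$. This gives
$$\mathbb E\Delta\le C\delta+C\sqrt\delta+C|\log\delta|^{-1/2}.$$
By (7), for large $n$ we have $\mathbb E|P_i-P_i'|\le\delta_1^2$, where $\delta_1=C|\log\delta|^{-1/4}$ does not depend on the shifts.

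The law of $P_i-\sigma_i$ is determined by $\nu_i$. By averaging over $\sigma_i$, we can therefore choose it so that $\mathbb P(\operatorname{dist}(P_i,\mathbb Z)\le\delta_1)\le2\delta_1$. If $k_i\ne k_i'$, then either this event occurs or $|P_i-P_i'|>\delta_1$. Hence
$$\mathbb E|k_i-k_i'|\le\mathbb E|P_i-P_i'|+\mathbb P(k_i\ne k_i')\le\delta_1^2+3\delta_1\le4\delta_1 .$$
By (6) and the concavity of $\Psi$,
$$\frac1\kappa\int_\kappa^{2\kappa}\operatorname{Ent}(\eta_r^\varepsilon)\,dr\le\operatorname{Ent}(\nu_0)+C\kappa+2\Psi(4\delta_1).\tag{11}$$

**Step 5: the limit.** Let $n\to\infty$ with $\kappa$ fixed. By (8), a subsequence of $\eta^\varepsilon$ converges to a plan $\eta$ from $\nu_0$ to $\nu_1$. It is $L$-optimal by (5), and $\ell\ge\lambda$ almost everywhere by Step 1. It satisfies (11) by lower semicontinuity and Fatou's lemma.

Pinsker's inequality gives
$$\tfrac14\|\eta_r-\nu_0\|^2\le\operatorname{Ent}(\eta_r)+\operatorname{Ent}(\nu_0)-2\operatorname{Ent}\big(\tfrac12(\eta_r+\nu_0)\big).$$
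For $r\le2\kappa$ we have $W_1(\eta_r,\nu_0)\le C\kappa$. By lower semicontinuity at $\nu_0$, the last entropy is at least $\operatorname{Ent}(\nu_0)-o(1)$ as $\kappa\to0$, uniformly in such $r$. Averaging over $r$ and using (11) finishes the proof. ∎

### Both endpoints

For the rest of the proof of Theorem 1, fix a regular $L$, admissible probability measures $\mu_0,\mu_1$, potentials $\varphi,\psi$, and an optimal coupling $\pi$ of cost $\mathcal C$.

Let $\bar\mu$ be the marginal of the restriction of $\pi$ to the diagonal. Put $\nu_i=\mu_i-\bar\mu$ and $M=|\nu_0|$. The plan $\bar\eta$ of constant geodesics with marginal $\bar\mu$ is good, so we may assume $M>0$. Let $\Gamma_\lambda=\Gamma\cap\{d\ge\lambda\}$, and let $G_\lambda$ be the closed set of geodesics with endpoints in $\Gamma_\lambda$.

**Lemma 6.** Let $0<\theta<M/8$. There exist $\lambda>0$, $s\in(0,\theta)$, a compact interval $J\subset(1-\theta,1)$ of positive length, a plan $\eta$ on $G_\lambda$, and a measure $\zeta\le\eta\otimes dr$ on $G_\lambda\times J$ such that
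$$\int L(\ell)\,d\eta\le\mathcal C,\qquad\eta_s\le\nu_0,\qquad(r,\gamma_r)_\#\zeta\le dr\otimes\nu_1,\qquad|\zeta|\ge(M-3\theta)|J|.$$

*Proof.* Choose $\lambda$ with $\pi(0<d<\lambda)\le\theta$, and apply Proposition 5 to $\pi|_{\{d\ge\lambda\}}$. We obtain a plan on $G_\lambda$ and a time $s\in(0,\theta)$ at which its marginal is within $\theta$ of its initial marginal. Multiplying by a suitable $[0,1]$-valued function of $\gamma_s$ gives a plan $\eta'$ on $G_\lambda$ with
$$\eta'_s\le\nu_0,\qquad\eta_1'\le\nu_1,\qquad|\eta'|\ge M-2\theta,\qquad\int L(\ell)\,d\eta'\le\mathcal C.$$

Consider the regular cost $L_s(x)=(1-s)L(x/(1-s))$. Glue any coupling of $\eta'_s$ and $\eta'_1$ to $(\gamma_0,\gamma_s)_\#\eta'$, and integrate (4) with $r=s$. This shows that its $L_s$-cost is at least $(1-s)\int L(\ell)\,d\eta'$. Hence $(\gamma_s,\gamma_1)_\#\eta'$ is $L_s$-optimal. Moreover, for every $L_s$-optimal coupling, both inequalities in (4) are equalities almost everywhere.

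Apply Proposition 5, with time reversed, to $(\gamma_s,\gamma_1)_\#\eta'$ and $L_s$. Reparametrize the resulting plan on $[s,1]$ and glue it to the restriction of $\eta'$ to $[0,s]$. By the equality case of (4), the glued curves lie in $G_\lambda$ and have the same speed as their first parts.

We obtain a plan $\eta$ with the same mass and cost as $\eta'$, and the same marginals at times $s$ and $1$. It satisfies $\int_J\|\eta_r-\eta_1\|\,dr\le\theta|J|$ for some interval $J\subset(1-\theta,1)$. Finally, multiply $\eta\otimes dr$ by a $[0,1]$-valued function of $(r,\gamma_r)$ so that its image is at most $dr\otimes\eta_1$. This can be done while losing mass at most $\theta|J|$. ∎

## 4. Levels and widths

Fix the data of Lemma 6. The *level* of a pair $(x,y)\in\Gamma_\lambda$ at distance $\ell$ is
$$a=\varphi(x)-sL(\ell)=\psi(y)+(1-s)L(\ell).$$
Levels lie in a bounded interval. We write $a(\gamma)$ for the level of $(\gamma_0,\gamma_1)$. For $a\in\mathbb R$ and $z\in X$ define
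$$u(a,z)=\inf_{x\in X_0}\Big[d(x,z)-s\,\Theta\Big(\frac{\varphi(x)-a}{s}\Big)\Big].$$
This function serves as a signed distance from level $a$. It is $1$-Lipschitz in $z$. It is locally Lipschitz and locally semiconcave in $a$, uniformly in $z$. Define the Borel function
$$Q(a,z)=\limsup_{n\to\infty}n^2\big[u(a+\tfrac1n,z)+u(a-\tfrac1n,z)-2u(a,z)\big].$$

**Lemma 7.** Let $(x,y)\in\Gamma_\lambda$ have level $a$ and distance $\ell$, and let $z\in Z_r(x,y)$ with $0\le r\le1$. Then
$$u(a+h,z)=(r-s)\ell+\frac h{L'(\ell)}+O(h^2),\tag{12}$$
uniformly in these data and in $h$ in a bounded set. In particular, $(a,z)$ determines $\ell$ and $r$. If $r>s$, the *width*
$$w(a,z)=\frac1{L'(\ell)}+(r-s)\frac{L'(\ell)^2}{L''(\ell)}\,Q(a,z)$$
is finite and nonnegative.

*Proof.* Taking $x$ as a competitor gives
$$u(a+h,z)\le r\ell-s\,\Theta(L(\ell)-h/s),$$
which is the upper bound in (12).

Now let $r>s$ and $x'\in X_0$. By (4), or by $e\ge0$ if $r=1$,
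$$\varphi(x')-a+(r-s)L(\ell)\le rL(d(x',z)/r).$$
Since $\Theta$ is increasing and concave, it follows that
$$d(x',z)\ge s\,\Theta\Big(\frac{\varphi(x')-a-h}s\Big)+(r-s)\,\Theta\Big(L(\ell)+\frac h{r-s}\Big).$$
Therefore
$$u(a+h,z)\ge(r-s)\,\Theta\big(L(\ell)+h/(r-s)\big).$$
The case $r=1$, together with $u(a+h,z)\ge u(a+h,y)-d(z,y)$, gives the uniform lower bound in (12) for every $r\in[0,1]$. The case of general $r>s$ gives
$$(r-s)Q(a,z)\ge\Theta''(L(\ell))=-L''(\ell)/L'(\ell)^3,$$
that is, $w\ge0$. Finiteness follows from (12). ∎

For $z\in X$, let $A_z$ be the set of levels of pairs $(x,y)\in\Gamma_\lambda$ such that $z\in Z_r(x,y)$ for some $r\in(s,1)$. This set is analytic, hence Lebesgue measurable. For $a\in A_z$, write $\ell_z(a)$ and $r_z(a)$ for the corresponding distance and time.

**Lemma 8.** The map $r_z$ is injective and Lipschitz on $A_z$. For measurable $g\ge0$,
$$\int_{A_z}g(a)\,\frac{w(a,z)}{\ell_z(a)}\,da=\int_{r_z(A_z)}g(r_z^{-1}(r))\,dr.\tag{13}$$

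*Proof.* Injectivity follows from Lemma 4 with $e=e'=0$. For $a,a'\in A_z$, apply (12) from $a$ to $a'$ and from $a'$ to $a$, and add. This shows that $\partial_au(a,z)=1/L'(\ell_z(a))$ is Lipschitz on $A_z$. Hence so are $\ell_z$ and $r_z=s+u(\cdot,z)/\ell_z$.

The semiconcave function $u(\cdot,z)$ is twice differentiable almost everywhere. So $Q=-L''(\ell_z)\,\ell_z'/L'(\ell_z)^2$ almost everywhere on $A_z$. Differentiating $u=(r_z-s)\ell_z$ now gives $\ell_zr_z'=w$ almost everywhere. Thus (13) is the area formula. ∎

For $(\gamma,r)\in G_\lambda\times J$ write $w(\gamma,r)=w(a(\gamma),\gamma_r)$. By Lemma 4, the level, length and width are functions of $(r,\gamma_r)$.

We have $w>0$ $\zeta$-almost everywhere. Indeed, take a compact subset of $\{w=0\}$ and its image under $(\gamma,r)\mapsto(r,\gamma_r)$. By (13), the section of this image at each fixed $z$ is Lebesgue null. Since $(r,\gamma_r)_\#\zeta\le dr\otimes\nu_1$, the compact set is $\zeta$-null.

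By Lusin's theorem we may therefore restrict $\zeta$ to a compact set $\mathcal K\subset G_\lambda\times J$ on which $w$ is continuous and positive, keeping
$$|\zeta|\ge(M-4\theta)|J|.$$

## 5. Proof of Theorem 1

We keep $\theta$ and all the objects above fixed, and let $\varepsilon\to0$ along a sequence. Constants in $O(\cdot)$ may depend on these fixed objects.

### Step 1: the pieces

For $k=(b,R)\in\varepsilon\mathbb Z\times\varepsilon^2\mathbb Z$ put
$$\mathcal K_k=\{(\gamma,r)\in\mathcal K:\ b-\varepsilon<a(\gamma)\le b,\quad0\le u(b,\gamma_r)-R<\varepsilon\,w(\gamma,r)\}.$$
We keep only the finitely many $k$ with $\mathcal K_k\ne\emptyset$. On the closure of $\mathcal K_k$, with $h=b-a(\gamma)\in[0,\varepsilon]$, formula (12) gives
$$u(b,\gamma_s)=\frac h{L'(\ell)}+O(\varepsilon^2),\qquad u(b,\gamma_r)=(r-s)\ell+\frac h{L'(\ell)}+O(\varepsilon^2).$$
In particular, $R=(r-s)\ell+O(\varepsilon)\ge\lambda/2$. Define
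$$\zeta_k=(1-\theta)\frac{\ell}{\varepsilon w}\mathbf 1_{\mathcal K_k}\,\zeta,\qquad\pi_k=(\gamma_s,\gamma_r)_\#\zeta_k,\qquad\alpha_k=\frac{\varepsilon^2}{|J|R}.$$
Each $(\gamma,r)\in\mathcal K$ belongs to $w/\varepsilon+O(1)$ of the sets $\mathcal K_k$. Hence
$$\sum_k\alpha_k\zeta_k=\Big(\frac{1-\theta}{r-s}+O(\varepsilon)\Big)\frac{\zeta}{|J|},\qquad 1-\theta\le\frac{1-\theta}{r-s}\le1+2\theta.\tag{$*$}$$

*For small $\varepsilon$, the marginals of every $\pi_k$ are at most $\nu_0$ and $\nu_1$ respectively.*

For the first marginal, fix $\gamma$. Let $I=\{r:(\gamma,r)\in\mathcal K_k\}$ and $w^*=\sup_Iw(\gamma,\cdot)$. By the expansion of $u(b,\gamma_r)$, the set $I$ lies in an interval of length $(\varepsilon w^*+O(\varepsilon^2))/\ell$. Since $w$ is uniformly continuous and bounded away from zero on $\mathcal K$,
$$\int_I\frac{\ell}{\varepsilon w}\,dr\le1+o(1)$$
uniformly in $\gamma$ and $k$. Now use $\zeta\le\eta\otimes dr$, $\eta_s\le\nu_0$, and the factor $1-\theta$.

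For the second marginal, use $(r,\gamma_r)_\#\zeta\le dr\otimes\nu_1$. The density of this marginal with respect to $\nu_1$ at $z$ is at most $\varepsilon^{-1}\int\ell/w\,dr$, where the integral is over the times $r_z(a)$ with $a\in A_z\cap(b-\varepsilon,b]$ and $w(a,z)>0$. By (13), this is at most $1$.

### Step 2: replacement by good plans

Put $e_k(x,y)=d(x,y)-u(b,y)+u(b,x)\ge0$. Almost everywhere for $\pi_k$, we have $e_k=O(\varepsilon^2)$ and $d=R+O(\varepsilon)$.

Discard the zero pieces. Let $\pi'$ be any $L_0$-optimal coupling of the marginals of $\pi_k$. Write $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ for averages under $\pi_k$ and $\pi'$. Jensen's inequality and Taylor's formula give
$$L_0(\langle d\rangle')\le\langle L_0(d)\rangle'\le\langle L_0(d)\rangle\le L_0(\langle d\rangle)+O(\varepsilon^2).$$
Since $L_0'\ge L_0'(\lambda/2)>0$ on $[\lambda/2,\infty)$, we get $\langle d\rangle'\le\langle d\rangle+O(\varepsilon^2)$. The two couplings have the same marginals, so $\langle e_k\rangle'=O(\varepsilon^2)$. Thus the closed set $F_k=\{e_k\ge\varepsilon^{3/2}\}$ carries a fraction $O(\sqrt\varepsilon)$ of the mass of $\pi'$.

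Among these optimal couplings, choose $\pi'$ to *maximize* $\pi'(F_k)$. A maximizer exists by weak compactness and upper semicontinuity. Let $\mu_0^k,\mu_1^k$ be the marginals of $\pi'|_{F_k^c}$.

Every $L_0$-optimal coupling $\pi''$ of $\mu_0^k,\mu_1^k$ satisfies $\pi''(F_k)=0$. Otherwise $\pi''+\pi'|_{F_k}$ would be optimal and would contradict the maximality of $\pi'$.

Let $\eta^k$ be a good $L_0$-optimal plan from $\mu_0^k$ to $\mu_1^k$, and put
$$\hat\eta=\bar\eta+\sum_k\alpha_k\eta^k.$$
The plans $\bar\eta$ and $\eta^k$ are good, and their endpoint marginals are at most $\mu_0$ and $\mu_1$.

The images of $\zeta/|J|$ under $\gamma_s$ and $\gamma_r$ are at most $\nu_0$ and $\nu_1$, and have mass at least $M-4\theta$. Also, $\eta^k$-almost every geodesic has length $R+O(\varepsilon)$, while $R\le\ell+O(\varepsilon)$ on $\mathcal K_k$. So $(*)$ gives
$$\|\hat\eta_i-\mu_i\|\le6\theta+O(\sqrt\varepsilon)\quad(i=0,1),\qquad\int L(\ell)\,d\hat\eta\le(1+2\theta)\,\mathcal C+O(\varepsilon).\tag{$**$}$$

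### Step 3: the overlap

Fix $t\in(0,1)$; constants may now depend on $t$. A *witness for $k$ at $z$* is a pair of points $(\gamma,r),(\gamma',r')$ in the closure of $\mathcal K_k$ such that
$$e_k(\gamma_s,\gamma'_{r'})\le\varepsilon^{3/2},\qquad z\in Z_t(\gamma_s,\gamma'_{r'}).$$
The set $S_k$ of points with a witness for $k$ is closed, and $\eta_t^k$ is concentrated on it by Step 2.

**Claim.** The functions $\Sigma_\varepsilon=\sum_k\alpha_k\mathbf 1_{S_k}$ are uniformly bounded, and
$$\limsup_{\varepsilon\to0}\Sigma_\varepsilon(z)\le\frac1{1-2\theta}\qquad\text{for every }z.$$
If $A_z=\emptyset$, then $\Sigma_\varepsilon(z)\to0$.

*Proof.* Fix $z$. For a witness put $x=\gamma_s$, $y=\gamma'_{r'}$ and
$$V=\frac{1-t}{L'(\ell(\gamma))}+t\,w(\gamma',r').$$
Since $u(b,\cdot)$ is $1$-Lipschitz,
$$|u(b,z)-(1-t)u(b,x)-t\,u(b,y)|\le e_k(x,y).$$
The expansion of $u(b,x)$ in Step 1 and the definition of $\mathcal K_k$ then give
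$$-C\varepsilon^{3/2}\le u(b,z)-tR\le\varepsilon V+C\varepsilon^{3/2}.$$

For $a\in(b-\varepsilon,b]$, let $g_\varepsilon(a)$ be the supremum of $V/R$ over all $R$ and all witnesses for $(b,R)$ at $z$. Set $g_\varepsilon(a)=0$ if there are none. These step functions are uniformly bounded and vanish outside a fixed bounded interval.

For fixed $b$, the values of $R$ that have a witness differ from each other by $O(\varepsilon)$. Their number is at most $(\sup V)/(t\varepsilon)+O(\varepsilon^{-1/2})$. Summing the weights over $R$, and then over the $O(1/\varepsilon)$ values of $b$, gives
$$\Sigma_\varepsilon(z)\le\frac1{t|J|}\int g_\varepsilon(a)\,da+O(\sqrt\varepsilon).$$
The constants do not depend on $z$, so $\Sigma_\varepsilon$ is uniformly bounded.

Now fix $a$ with $g(a):=\limsup_{\varepsilon\to0}g_\varepsilon(a)>0$. By compactness of $\mathcal K$, witnesses approaching this upper limit subconverge to points $(\gamma,r),(\gamma',r')\in\mathcal K$, both of level $a$. Let $\ell,\ell'$ be their lengths, and put $x=\gamma_s$, $y=\gamma'_{r'}$. In the limit,
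$$z\in Z_t(x,y),\qquad d(x,y)=u(a,y)-u(a,x)=(r'-s)\ell',\qquad g(a)=\frac V{(r'-s)\ell'}.$$

The function $u(\cdot,y)-u(\cdot,x)$ is at most $d(x,y)$, so it is maximal at $a$. By (12), its derivative there is $1/L'(\ell')-1/L'(\ell)$. Hence $\ell=\ell'$.

Since the levels also agree, $\varphi(\gamma_0)-\psi(\gamma'_1)=L(\ell)$, and so $d(\gamma_0,\gamma'_1)\ge\ell$. On the other hand, the chain $\gamma_0,x,z,y,\gamma'_1$ has length
$$s\ell+(r'-s)\ell+(1-r')\ell=\ell.$$
Therefore $(\gamma_0,\gamma_1')\in\Gamma_\lambda$ has level $a$, and
$$a\in A_z,\qquad\ell_z(a)=\ell,\qquad r_z(a)=s+t(r'-s)\in J_t:=s+t(J-s).$$

By (12), $u(a,y)-u(a,z)=d(z,y)$. So $u(\cdot,y)-u(\cdot,z)$ is also maximal at $a$, which gives $Q(a,y)\le Q(a,z)$. This yields the width inequality
$$V=\frac1{L'(\ell)}+t(r'-s)\frac{L'(\ell)^2}{L''(\ell)}Q(a,y)\le w(a,z).\tag{14}$$

Thus $g$ vanishes outside $\{a\in A_z:r_z(a)\in J_t\}$. On that set it is at most $w(a,z)/((1-2\theta)\ell_z(a))$. The reverse Fatou lemma and (13) give
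$$\limsup_{\varepsilon\to0}\int g_\varepsilon\,da\le\int g\,da\le\frac{|J_t|}{1-2\theta}=\frac{t|J|}{1-2\theta}.$$
If $A_z=\emptyset$, then $g=0$. This proves the claim. ∎

The measure $\bar\mu$ is concentrated on $S=\{z:(z,z)\in\Gamma\}$. By Lemma 4, $A_z=\emptyset$ for $z\in S$. The overlap $\Omega_t$ of $\hat\eta$ is at most $\mathbf 1_S+\Sigma_\varepsilon$ almost everywhere. It vanishes outside a ball $B$ that depends only on $\mu_0,\mu_1$. The claim and the reverse Fatou lemma therefore give
$$\limsup_{\varepsilon\to0}\int(\Omega_t-1)^+dm\le\frac{2\theta}{1-2\theta}\,m(B).\tag{15}$$

### Step 4: conclusion

Take $\theta_n\to0$ and enumerate the rationals in $(0,1)$. For each $n$, choose $\varepsilon_n$ so small that the $\varepsilon$-errors in $(**)$ are at most $1/n$, and so that the bound in (15) holds up to $1/n$ at the first $n$ rational times.

The resulting plans $\hat\eta^n$ satisfy the hypotheses of Lemma 3. A subsequence converges to a good plan from $\mu_0$ to $\mu_1$. By $(**)$ its cost is at most $\mathcal C$, so it is $L$-optimal. This proves Theorem 1. ∎

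## 6. Consequences

**Proof of Corollary 2.** Each function $r^p$ with $1\le p<\infty$ is allowed both as $L_0$ and as $L$ in Theorem 1. This gives the equivalence.

For part 1, let $\eta^p$ be a good $r^p$-optimal plan. By Lemma 3, a subsequence converges as $p\to\infty$ to a good plan $\eta$. For $q\le p$ we have $\|\ell\|_{L^q(\eta^p)}\le W_\infty(\mu_0,\mu_1)$. Letting $p\to\infty$ and then $q\to\infty$ gives $\ell\le W_\infty(\mu_0,\mu_1)$ $\eta$-almost everywhere. So $(\eta_t)$ is a $W_\infty$-geodesic.

For part 2, recall from [6] that
$$w_L(\mu_0,\mu_1)=\inf\Big\{\lambda>0:\ \min_\pi\int L(d/\lambda)\,d\pi\le1\Big\}.$$
Assume $\mu_0\ne\mu_1$, put $\lambda=w_L(\mu_0,\mu_1)$, and apply Theorem 1 to $L(\cdot/\lambda)$. The supports are bounded, so the optimal cost is continuous in $\lambda$. The resulting good plan therefore satisfies $\int L(\ell/\lambda)\,d\eta\le1$. Hence $w_L(\eta_s,\eta_t)\le|t-s|\lambda$ for all $s,t$, and $(\eta_t)$ is a geodesic. ∎

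The papers [1, 3] use Sturm's family with $N<\infty$ and $m(X)=1$, and test it on all absolutely continuous measures with finite $p$-th moment. The next statement shows that their definition agrees with ours. Corollary 2 thus contains [1, Theorem 1.1] with both non-branching hypotheses removed.

**Proposition 9.** Suppose that $m(X)<\infty$, $N<\infty$, and $\mathrm{CD}_p(K,N)$ holds for Sturm's family. Then any two probability measures $\mu_i=\rho_im$ with finite $p$-th moments are joined by a good $r^p$-optimal plan.

*Proof.* By Corollary 2, $\mathrm{CD}_2(K,N)$ holds. Sturm's Bishop–Gromov inequality implies that closed bounded subsets of $\operatorname{supp}m$ are compact [10, part II, §2]. Its proof uses only normalized restrictions of $m$ to bounded sets, and these are admissible.

Fix $o\in X$. Restrict an optimal coupling to the set where $\rho_0(x)$, $\rho_1(y)$, $d(x,o)$ and $d(y,o)$ are all at most $n$. Let $\eta^n$ be a good optimal plan between the marginals of this restriction. These marginals are at most $\mu_0,\mu_1$ and converge to them in total variation. The geodesics lie in $\operatorname{supp}m$, so the plans are tight. Any limit $\eta$ is optimal, by lower semicontinuity of the cost.

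Since $v\le0$, the right side of (1) passes to the limit as in Lemma 3. Because $m(X)<\infty$, the functional $-\int\rho^{1-1/N'}dm$ is weakly lower semicontinuous, where $\rho$ is the density of the absolutely continuous part [10, part II, §1]. So (1) holds for $\eta$ with this interpretation of $\rho_t$. Letting $N'\to\infty$ gives $\int\rho_t\,dm\ge1$. Hence $\eta_t\ll m$, and $\eta$ is good. ∎
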